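\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\bH}{\mathbf H}
\newcommand{\sC}{\mathsf C}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{lem}{{\sc Lemma}}[section]
\newtheorem{prop}[lem]{{\sc Proposition}}
\theoremstyle{definition}
\newtheorem{defn}[lem]{{\sc Definition}}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title[Optimal $L^\infty$ bounds]{Optimal $L^\infty$ bounds for eigenfunctions on almost every negatively curved surface}
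\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Sarnak's conjectured bound $\|u\|_{L^\infty}=O(\lambda^\varepsilon)\|u\|_{L^2}$ for all Laplace eigenfunctions of almost every negatively curved metric on a compact surface. The measure is Gaussian, lives on any prescribed conformal class, and can be chosen to be carried by smooth metrics. The bound extends to spectral clusters as wide as the mean level spacing. We also show that the mass of every eigenfunction equidistributes on the surface at the rate $\lambda^{-1/2+\varepsilon}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian surface without boundary, and let $\{u_j\}$ be an orthonormal basis of $L^2(M)$ with
\begin{equation}
(-\Delta_g-\lambda_j^2)u_j=0.
\end{equation}
The estimate $\|u_j\|_{L^\infty}=O(\lambda_j^{1/2})$ holds on every surface \cite{Ho}, and zonal harmonics attain it. When the curvature is negative, Sarnak \cite{Sa} (see also \cite{IS}) conjectured that
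\begin{equation}\label{e:sarnak}
\|u_j\|_{L^\infty}=O_\varepsilon(\lambda_j^{\varepsilon})\qquad\text{for every }\varepsilon>0.
\end{equation}
The best bound known for all such surfaces gains only a factor $(\log\lambda_j)^{-1/2}$ over $\lambda_j^{1/2}$ \cite{Be}. To our knowledge, \eqref{e:sarnak} has not been established for any negatively curved surface.

\begin{theo}\label{t:dense}
In every conformal class on $M$, the smooth negatively curved metrics that satisfy \eqref{e:sarnak} are $C^\infty$ dense among all smooth negatively curved metrics.
\end{theo}

This follows from an almost sure statement. Fix a smooth metric $g_0$, with a real orthonormal basis of eigenfunctions $e_k$ of frequencies $\mu_0\le\mu_1\le\cdots$. Put $s_0=10^5$.

\begin{defn}
Let $\varrho_0\in H^{s_0}(M)$ be real and let $0<\sigma_k\le C(1+k)^{-s_0}$. The associated \emph{random metric} is
$$g=(\varrho_0+\phi)g_0,\qquad \phi=\sum_k\sigma_k\xi_ke_k,$$
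where the $\xi_k$ are independent standard Gaussians. A property holds for \emph{almost every negatively curved $g$} if it holds almost surely on the event that $\varrho_0+\phi>0$ and $g$ has negative curvature.
\end{defn}

\begin{theo}\label{t:main}
There is a positive sequence $\sigma_k^*=O(k^{-\infty})$, depending only on $g_0$, such that the following holds for every $\varrho_0$ whenever $\inf_k\sigma_k/\sigma_k^*>0$. For almost every negatively curved $g$ and every $\varepsilon>0$,
\begin{equation}\label{e:cluster}
\sup_{x\in M}\ \sum_{\lambda^2\le\lambda_j^2\le\lambda^2+1}|u_j(x)|^2=O(\lambda^\varepsilon),\qquad\lambda\to\infty .
\end{equation}
Moreover, for each $f\in L^\infty(M)$, almost every negatively curved $g$ and every $\varepsilon>0$,
\begin{equation}\label{e:que}
\int_Mf|u_j|^2\,dA_g=\frac1{\operatorname{Area}(M,g)}\int_Mf\,dA_g+O(\lambda_j^{-\frac12+\varepsilon}).
\end{equation}
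\end{theo}

To obtain Theorem~\ref{t:dense}, let $g_0$ be negatively curved and take $\varrho_0=1$ and $\sigma_k=t\sigma_k^*$ with $t$ small.

\begin{rem}
The theorem covers all power laws $\sigma_k=(1+k)^{-s}$ with $s\ge s_0$, as well as measures on $C^\infty(M)$. No eigenfunctions are discarded. The bound \eqref{e:cluster} also shows that all $L^p$ norms and all multiplicities are $O(\lambda^\varepsilon)$. We prove nothing about an individual metric given in advance, such as a hyperbolic one.
\end{rem}

\subsection{Relation with previous results}
Galkowski--Toth \cite{GT} and Galkowski \cite{Ga} deduce $\|u_j\|_{L^\infty}=o(\lambda_j^{1/2})$ from information about defect measures. The introduction of \cite{GT} points to polynomial improvements as the expected, and largely unproved, behavior. Dynamical hypotheses give $o(1)$ or logarithmic gains \cite{SZ,CG1}. For typical metrics, Canzani--Galkowski \cite{CG2} obtain a logarithmic gain in the Weyl law. Iwaniec--Sarnak \cite{IS} obtain the exponent $5/12$ for Hecke eigenfunctions on arithmetic surfaces.

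The closest earlier work is that of Ingremeau--Vogel \cite{IV}. They conjugate the Laplacian of a negatively curved manifold by a random propagator that depends on the frequency. On surfaces, they obtain the exponent $5/14$ for the eigenfunctions of the resulting pseudodifferential operator. Averages over perturbations of the metric are studied in \cite{CJT}. Kim--Tao \cite{KT} prove polynomial bounds on random covers, at fixed energy and in terms of the degree. In Theorem~\ref{t:main}, one metric serves for all frequencies and the exponent is optimal.

The estimate \eqref{e:que} is a quantitative form, in position space, of the quantum unique ergodicity conjectured in \cite{RS}; see \cite{An,Li,DJN} for deterministic results. Its exponent is the one predicted by Luo--Sarnak \cite{LS} in the arithmetic case.

\subsection{The method}
At frequency $\lambda$, a smooth metric has only $\lambda^{o(1)}$ effective parameters, while a unit spectral window contains about $\lambda$ eigenvalues. We split the Gaussian field into independent pieces of decreasing variance, so that the same few parameters can be used again at each energy scale $\eta$. Suppose that, on a window of width $\eta$, the covariance of the perturbation is close to that of the Gaussian orthogonal ensemble (GOE) in a few operator norms. We show that moments of the resolvent then agree, up to a large negative power of $\lambda$, with a signed combination of moments for ensembles containing a true GOE component. From this we recover the hypothesis at a smaller scale, and we continue down to $\eta=\lambda^{-1+\varepsilon}$. The geodesic flow is used only to start the induction.

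Several ingredients are borrowed. The long time WKB construction is modeled on \cite{An,AN}, and the grouping of geodesics by their encounters on \cite{SR}. The main condition on the covariance is that of a quantum expander \cite{Ha}. Gaussian interpolation is used as in \cite{BBvH}, and chord diagrams are estimated by rows and columns as in \cite{Bu}. Following characteristics and then removing the GOE component is the strategy of \cite{vSW,CEH}. Lemma~\ref{l:accretive} is of Kallman--Rota type \cite{KR}.

\section{A version of Theorem~\ref{t:main} at one frequency}

Put $\tau=10^{-3}$. Let $\mc G(\mathfrak m,\lambda)$ be the set of metrics $g=\varrho g_0$ such that
\begin{itemize}
\item $\varrho$ is a combination of the $e_k$ with $\mu_k\le\lambda^\tau$, with $\|\varrho\|_{H^{s_0}}\le\mathfrak m$ and $\varrho\ge1/\mathfrak m$;
\item $g$ has curvature at most $-1/\mathfrak m$ and injectivity radius at least $10$.
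\end{itemize}
Fix an even $\vartheta\in C_c^\infty(\R)$, positive on $(-1,1)$ and zero elsewhere. Let $\mathsf c(|x|)$ be the convolution of $\vartheta(|x|)$ with itself on $\R^2$, and normalize $\vartheta$ so that $\int_0^\infty\mathsf c=\pi$. For a positive function $\varrho'$, set
$$\zeta_r(x)=r^{-3/2}\int_M\varrho'(u)^{3/2}\,\vartheta\big(\varrho'(u)^{1/2}\dist_{g_0}(x,u)/r\big)\,d\mathsf W(u),$$
where $\mathsf W$ is white noise on $(M,g_0)$. Let $\bar\zeta_r$ be the average of $\zeta_r$ for $g_0$. Fields with different radii use independent white noises.

\begin{theo}\label{t:local}
Let $\mathfrak m\ge1$, $0<\beta\le s_0^{-2}$ and $r=\lambda^{-\beta}$. There are negative powers $r_0\geq r$ and $\Gamma_0$ of $\lambda$ such that the following holds for $\lambda\ge\lambda(\mathfrak m,\beta)$. Let $g=\varrho g_0\in\mc G(\mathfrak m,\lambda)$ and $|\varrho'-\varrho|\le\lambda^{-1/3}$. Let $f$ be real, with $|f|\le1$ and $\int f\,dA_g=0$. Put
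$$\bH=\frac{-\Delta_g-\lambda^2}{2\lambda}+\frac\zeta\varrho,\qquad \zeta=r_0^{-1}\zeta_{r_0}+\Gamma_0^{1/2}(\zeta_r-\bar\zeta_r).$$
With probability at least $1-\lambda^{-50}$, every $u$ with $\|u\|_{L^2}=1$ and $\|\bH u\|_{L^2}\le\lambda^{-1+10\beta}$ satisfies
$$\|u\|_{L^\infty}\le\lambda^{6\beta},\qquad \Big|\int f|u|^2dA_g\Big|\le\lambda^{-\frac12+6\beta}.$$
\end{theo}

\begin{proof}[Proof that Theorem~\ref{t:local} implies Theorem~\ref{t:main}]
Let $\mathfrak m(\lambda)\to\infty$ and $\beta(\lambda)\to0$ so slowly that Theorem~\ref{t:local} applies for all large $\lambda$, that $\lambda^{\beta}\to\infty$, and that the constants below which depend on $(\mathfrak m,\beta)$ are $\lambda^{o(1)}$. Define
$$\sigma_k^*=\sup\{\lambda^{-1/4}:\ \lambda\ge1,\ \lambda^{2\beta(\lambda)}\ge\mu_k\}.$$
This sequence is positive and rapidly decreasing. The hypotheses and conclusions of Theorem~\ref{t:main} are unchanged when $g$ is multiplied by a constant, so it suffices to consider metrics with injectivity radius above $20$.

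Fix $\lambda$ and write $\phi=\phi'+\phi''$ with independent Gaussian summands, where $\phi''$ has the law of $\lambda^{-1/2}\phi$. Let $\Pi$ and $\Pi'$ project onto the $e_k$ with $\mu_k\le\lambda^\tau$ and $\mu_k\le\lambda^{2\beta}$, respectively. Condition on $\phi'$, and use $\varrho'=\Pi(\varrho_0+\phi')$ to define $\zeta$. We need only consider $1/(2\mathfrak m)\le\varrho'\le C\mathfrak m$.

The covariance of $2\lambda^{-1}\Pi'\zeta$ is $O(\lambda^{-2}r_0^{-1})$, whereas that of $\phi''$ is at least $c\lambda^{-3/2}$ on the range of $\Pi'$. We may therefore realize
$$\Pi\phi''=\psi-2\lambda^{-1}\Pi'\zeta$$
with $\psi$ independent of $\zeta$. Put $\varrho=\varrho'+\psi$. Outside an event of probability $\lambda^{-50}$,
$$|\varrho-\varrho'|\le\lambda^{-1/3},\qquad \|\lambda^{-1}\zeta\|_{H^{s_0}}\le\lambda^{-3/4},\qquad \varrho_0+\phi=\varrho-2\lambda^{-1}\zeta+O_{C^2}(\lambda^{-10}).$$

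Suppose that $(\varrho_0+\phi)g_0$ satisfies the four inequalities in the definition of $\mc G(\mathfrak m,\lambda)$ with a factor $2$ to spare. Then $\varrho g_0\in\mc G(\mathfrak m,\lambda)$. Since $\Delta_{\varrho g_0}=\varrho^{-1}\Delta_{g_0}$, every combination $u$ of the eigenfunctions in \eqref{e:cluster} has $\|\bH u\|\le\lambda^{-1+10\beta}\|u\|$. Apply Theorem~\ref{t:local} conditionally on $(\phi',\psi)$, to $u=\sum\overline{u_j(x)}u_j$ and to $u=u_j$. The probability that the supposition holds, but \eqref{e:cluster} or \eqref{e:que} fails in this window with $\varepsilon=13\beta$, is at most $2\lambda^{-50}$. Each negatively curved metric under consideration satisfies the supposition for all large $\lambda$. The Borel--Cantelli lemma, applied along $\lambda^2\in\mathbb N$, completes the proof.
\end{proof}

\subsection{Conventions}
The rest of the paper proves Theorem~\ref{t:local}. Each of
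\begin{equation}\label{e:order}
r,\qquad r_0,\qquad T^{-1},\qquad \epsilon,\qquad L^{-1},\qquad T_1^{-1}
\end{equation}
is a negative power of $\lambda$, \emph{with exponent sufficiently small in terms of the preceding ones}. We set
$$\Gamma_0=\epsilon/T,\qquad \kappa=r^{1/2},\qquad \eta_{\min}=\lambda^{-1}r^{-10}.$$
Constants $C,c$ that occur as exponents depend only on $g_0$ and $\mathfrak m$. Multiplicative constants may also depend on the exponents in \eqref{e:order} and on fixed auxiliary integers.

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(\lambda^{-\infty})$. It holds \emph{with high probability} (w.h.p.) if it fails with probability at most $\lambda^{-100+o(1)}$. Uniformity in continuous parameters is always obtained from a net of size $\lambda^C$. We allow for this union bound when choosing the order of a moment.

Put $P_0=(-\Delta_g-\lambda^2)/2\lambda$ and
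$$V_0=r_0^{-1}\zeta_{r_0}/\varrho,\qquad V^+=\zeta_r/\varrho=\int\vartheta_u\,d\mathsf W(u),\qquad V=(\zeta_r-\bar\zeta_r)/\varrho .$$
The covariance $\sC$ of $V^+$ is nonnegative, is supported in $\mc D=\{(x,x'):\dist(x,x')\le3r\}$, and satisfies
\begin{equation}\label{e:cov}
\sC(x,x')=r^{-1}\mathsf c(\dist(x,x')/r)+O(1).
\end{equation}
The covariance of $V$ differs from $\sC$ by three products $f_1(x)f_2(x')$ of size $O(r)$. For $0\le s\le\Gamma_0$, put $\mc V=V_0+\sqrt sV$ and $\bH_s=P_0+\mc V$. Then $|\mc V|\le r^{-2/3}$ w.o.p. The first $s_0-2$ derivatives of the metric are bounded. Every further derivative of the metric, and every derivative of $\mc V$, costs at most $\lambda^\tau$. Thus Egorov's theorem and the usual parametrix \cite[Chapters 10, 11]{Zw} apply for bounded times, with symbols in $S_\tau$.

Let $\mc H$ be the range of $\mathsf P=1_{|P_0|\le\lambda/2}$, equipped with a real orthonormal basis, and let $H_s=\mathsf P\bH_s\mathsf P$. Write $w(E)=\int\check w(t)e^{-itE}dt$. If $w$ and $w'$ are $O(\lambda^C\jb{E/\sqrt\lambda}^{-\infty})$, then
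\begin{equation}\label{e:trunc}
w(H_s)=w(\bH_s)+O(\lambda^{-\infty})
\end{equation}
as smooth kernels. Indeed, commuting $P_0$ repeatedly with $\mc V$ gives $\|P_0^k(X+i\sqrt\lambda)^{-k}\|\le C_k$ for $X=H_s$ and $X=\bH_s$. Eigenfunctions of either operator with eigenvalue in $[-\lambda^{2/3},\lambda^{2/3}]$ are therefore $O(\lambda^{-\infty})$ quasimodes of the other.

Write $\mathsf PV\mathsf P=\sum_{j\ge1}\xi_jA_j$, with $O(\lambda^4)$ independent standard Gaussians and real symmetric $A_j$. We denote this matrix by $V$ as well. Put $A_0=r^{1/2}\mathsf Pf\mathsf P$. If $|c|=1$, then
\begin{equation}\label{e:Ac}
\textstyle\sum_{j\ge0}c_jA_j\ \text{ is the compression of a function of mean zero and $L^2$ norm }O(r^{1/2}).
\end{equation}
The density of states of $P_0$ is $N=\lambda\operatorname{Area}(M,g)/2\pi$. We identify $\mc H\otimes\mc H$ with matrices under the Hilbert--Schmidt norm and define
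$$\mc S(X)=\sum_{j\ge1}A_jXA_j,\qquad R(X)=\mc S(X)-N^{-1}(\Tr X)\operatorname{Id}.$$
Let $\mc K:\mc H\otimes\mc H\to L^2(M^2)$ be multiplication by $\sC^{1/2}$. Then $\mc S^+=\mc K^*\mc K$ is the analogue of $\mc S$ for $V^+$, and $\mc S-\mc S^+=O(r)$ for both the operator and the Hilbert--Schmidt norm. For $X\ge0$,
\begin{equation}\label{e:balls}
\|\mc S^+(X)\|+\|\mc K(X\otimes1)\mc K^*\|\le Cr^{-1}\sup_B\|1_BX1_B\|,
\end{equation}
where $B$ ranges over balls of radius $3r$.

Finally, given a real symmetric $H$ with resolvent $G(z)=(H-z)^{-1}$ and a scale $\eta>0$, we put
\begin{equation}\label{e:hats}
\begin{gathered}
D=\eta^{1/2}|G(i\eta)|^{1/2},\qquad d=N\eta,\qquad \tr=d^{-1}\Tr,\\
K_j=\eta^{-1/2}DA_jD,\qquad \widehat R=\eta^{-1}(D\otimes D)R(D\otimes D),\qquad \widehat X=\eta D^{-1}XD^{-1}.
\end{gathered}
\end{equation}
Here $X$ is a matrix on $\mc H$. The contraction $D=D_\eta(H)$ increases with $\eta$.

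\section{Sums over long geodesics}

\subsection{Counting encounters}
Fix $q\ge1$ and $x_*\in M$. A \emph{system} $\mc F$ is a $q$-tuple of geodesic arcs with lengths in $[\frac12,T^4]$ and prescribed endpoints. Let $J(t)$ be the Jacobi field with $J(0)=0$ and $J'(0)=1$. Write $J(\mc F)$ for the product of its final values on the arcs. A \emph{time} is a choice of an arc and of an arclength parameter, and $\mc F(t)$ is the unoriented tangent line at time $t$. Put
$$r_1=r_0^{1/3},\qquad r_2=r_0^{1/4},\qquad r_3=r_0^{1/8},\qquad \ell=\log(1/r_0).$$
A time $t$ is \emph{bad} if $\mc F(t)$ is based in $B(x_*,r_2)$, or is within $r_2$ of some $\mc F(t')$ with $t'$ on another arc or $|t-t'|\ge1$. Cut the arcs into \emph{blocks} of length $\ell$, and let $\nu(\mc F)$ be the number of blocks containing a bad time. For a second system $\mc B$, with its own prescribed endpoints, write $\mc F\sim\mc B$ if the two sets of tangent lines are within Hausdorff distance $r_1$.

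Suppose $\mc F\sim\mc B$. Mark the bad blocks of $\mc B$, the first and last block of each arc, and the blocks that come within $r_2/2$ of a line at an end of $\mc F$. Call these blocks and their neighbors \emph{special}. Two separate passages near the same end are both bad, so there are at most $C(\nu(\mc B)+q)$ special blocks. We have the following property.
\begin{itemize}
\item[(F)] If $\mc B(s)$ is within $r_1$ of $\mc F(t)$, then, until $\mc B$ reaches a special block, $\mc B(s+u)$ stays within $Cr_1$ of $\mc F(t\pm u+o(1))$, on the same arc and with a fixed sign.
\end{itemize}
Indeed, $\mc F(t\pm1)$ is within $Cr_1$ of $\mc B(s+1)$, and it is within $r_1$ of some $\mc B(s')$. Since $s+1$ is not bad, $s'=s+1+O(r_1)$. Now iterate.

\begin{lem}\label{l:count}
For every $k\ge0$,
$$\sum_{\mc F\sim\mc B,\ \nu(\mc F)+\nu(\mc B)\ge k}J(\mc F)^{-1/2}J(\mc B)^{-1/2}\le Cr_0^{ck-Cq}.$$
\end{lem}

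\begin{proof}
By Cauchy--Schwarz for each value of $(\nu(\mc F),\nu(\mc B))$, it suffices to prove
\begin{equation}\label{e:two}
\#\{\mc B\sim\mc F:\nu(\mc B)=\nu\}\le T^{C(\nu+q)},\qquad \sum_{\nu(\mc F)=\nu}J(\mc F)^{-1}\le r_0^{c\nu-Cq}.
\end{equation}

For the first bound, record the positions of the special blocks and, to within $1/10$, the lengths of the arcs of $\mc B$. Cut each special block into $C$ pieces, on which geodesics starting $r_1$-close stay $r_1^{1/2}$-close. At the start of each piece, and of each run of nonspecial blocks, record the orientation and, to within $1/10$, a time of $\mc F$ whose line is $r_1$-close. By (F), these data determine the parametrized arcs of $\mc B$ to within distance $1$. They therefore determine the homotopy classes, and hence the arcs.

For the second bound, average the final endpoints over balls of radius $r_2$. This moves the arcs by $O(r_2)$ and changes $J$ by a bounded factor. The area element in polar coordinates is $J\,d\rho\,d\theta$. So, at a cost $r_0^{-Cq}$, it is enough to bound the measure of the initial angles $(\theta_1,\dots,\theta_q)$.

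Order the times first by arc and then by arclength. Call a time a \emph{return} if its line is based in $B(x_*,r_3)$, or is within $r_3$ of the line at a time earlier by at least $1/2$. On one arc, two such times differ by at least $19$, by the bound on the injectivity radius. Choose $\nu/3-q$ bad times that are $\ell$-separated and lie outside the first blocks. Those that are bad because of $x_*$, or of an earlier partner $t'$, are returns. Group the others according to the window of length $c\ell$ containing their later partner. In a group $t_1<\dots<t_j$, one partner is a return. Flowing for a time at most $c\ell$ also gives a return to $\mc F(t_1)$ near each of $t_2,\dots,t_j$, on the prolonged arcs. After thinning, we have $c\nu-Cq$ returns that are $C_1\ell$-separated from each other and from the starts of the arcs, where $C_1$ is a large constant.

At a cost $T^C$ per return, we fix an integer $t$ and a point $p$ such that the ray on $[t-2,t+2]$ meets $B(p,Cr_3)$. Here $p$ is $x_*$, a point on an earlier arc, or the point of the same ray at an integer time $t'\le t-10$. Fix the earlier arcs. Let $I$ be an interval of angles with $J(t)|I|\asymp r_3^{1/2}$ on which this event occurs somewhere. The signed distance from $p$ to the segment has derivative at least $cJ(t)$ in modulus on $I$, because $p$ either is fixed or moves with speed $J(t')\le(1-c)J(t-3)$. The event is thus confined to a subinterval of relative length $Cr_3^{1/2}$. By the next return, this subinterval has expanded enough to be cut into intervals of the same kind. Each return therefore contributes a factor $T^Cr_3^{1/2}$, which proves \eqref{e:two}.
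\end{proof}

\subsection{WKB for polynomial times}\label{s:wkb}
In polar coordinates $(\rho,\theta)$ about a lift of $y$ to the universal cover $\widetilde M$, put
$$\mathbf e=\lambda^{1/2}J^{-1/2}e^{i\lambda\rho-i\Phi},\qquad \Phi=\int_0^\rho\mc V\,d\rho .$$
A direct computation gives
\begin{equation}\label{e:conj}
\bH_s(\mathbf ea)=\mathbf e\,(-i\partial_\rho a+\lambda^{-1}\mc Qa),\qquad \mc Q=-\tfrac12e^{i\Phi}J^{1/2}\Delta J^{-1/2}e^{-i\Phi}.
\end{equation}
For $\rho\ge\frac12$, the function $u=\partial_\rho J/J$ lies in $[c,C]$, and $Y=J^{-1}\partial_\theta$ satisfies $[\partial_\rho,Y]=-uY$. Apply $Y^k$, $k\ge1$, to the Riccati equation for $u$, to $\partial_\rho\log J=u$ and to $\partial_\rho\Phi=\mc V$. Each equation acquires a damping coefficient of at least $ku$. By induction, the derivatives of $\log J$ and $\Phi$ obey the same bounds for all $\rho\ge\frac12$ as for $\rho\asymp1$.

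An \emph{amplitude of size $B$} is a function supported in $\frac12\le\rho\le T^4$ that is a polynomial of bounded degree in the white noises, and whose derivatives of order $k$ are $O(B\lambda^{\tau k})$ in every $L^p(\mathbb P)$. The operator $\mc Q$ multiplies sizes by at most $\lambda^{5\tau}$. A \emph{wave} is the function on $M$ obtained by summing $\mathbf ea$ over lifts. A \emph{$q$-wave} on $M^q$ is defined in the same way, from $q$ factors $\mathbf e$ or $\bar{\mathbf e}$ and an amplitude on $\widetilde M^q$. Each term in the squared modulus of a $q$-wave determines two systems: $\mc F$ from the factors $\mathbf e$, and $\mc B$ from the factors $\bar{\mathbf e}$.

\begin{lem}\label{l:phase}
In the expected squared modulus of a $q$-wave of size $\lambda^{O(1)}$, the terms with $\mc F\not\sim\mc B$ have total absolute value $O(\lambda^{-\infty})$.
\end{lem}

\begin{proof}
Suppose that a point of one system is at distance more than $10r_0$ from the other system. The bumps centered within $r_0/10$ of this point show that $\int_{\mc F}V_0-\int_{\mc B}V_0$ has variance at least $c/r_0$. The expectation of the term is then $O(e^{-c/r_0})$, and there are only $e^{CqT^4}$ terms.

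Otherwise, each subarc of length $r_0^{1/2}$ of one system is covered by the $10r_0$-neighborhoods of $O(T^4)$ unit segments of the other. It makes an angle $O(T^4r_0^{1/2})$ with one of them. Hence $\mc F\sim\mc B$.
\end{proof}

By Lemmas~\ref{l:count} and~\ref{l:phase}, a $q$-wave of size $B$ has mean square $O(\lambda^qr_0^{-Cq}B^2)+O(\lambda^{-\infty})$. Powers of waves are again waves, so we have bounds for all moments.

Let $\check w$ be smooth and supported in $[1,T^3]$, with all derivatives $O(T^2)$. Solve $(\partial_t+\partial_\rho)a=-i\lambda^{-1}\mc Qa$ by finitely many iterations, each of which gains $\lambda^{-9/10}$. By \eqref{e:conj}, the error in the Schr\"odinger equation is a wave of size $\lambda^{-A}$, with $A$ as large as we wish. The moment bound and Duhamel's formula on $M$ show that, up to such errors, $w(\bH_s)$ acts on waves by
\begin{equation}\label{e:transport}
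a\longmapsto\int\check w(t)\,(\mc P_ta)(\rho-t,\theta)\,dt .
\end{equation}
Here $\mc P_t$ is a differential operator, and $\mc P_t-1$ multiplies sizes by $\lambda^{-9/10}$. Applying powers of $\bH_s$ controls the errors in Sobolev norms. The same argument applies in each variable of a $q$-wave.

If $\check w$ is supported in $(\frac12,3)$, the usual parametrix and stationary phase show that $w(\bH_s)(\cdot,y)$ is a wave. By a partition of unity in $t$ and \eqref{e:transport}, the same holds for every $w$ as above. For $s=0$ its amplitude is, w.o.p.,
\begin{equation}\label{e:leading}
(2\pi)^{-1/2}e^{-i\pi/4}\,\check w(\rho)+O(\lambda^{-1}r_0^{-C}),
\end{equation}
since the first correction involves fewer than $s_0-2$ derivatives of $g$ and $V_0$. The single term $\mathbf ea$ describes the corresponding kernel $\widetilde w$ on $\widetilde M$. Finally, the moment bound gives, for every $s$,
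\begin{equation}\label{e:pointwise}
\sup_{x,y}|w(H_s)(x,y)|\le\lambda^{1/2}r_0^{-C}\qquad\text{w.o.p.}
\end{equation}

\section{The covariance at scale $1/T$}

\subsection{Local estimates}
Fix a real even $\varphi$ with $\check\varphi\in C_c^\infty(-4,4)$ and $\check\varphi=1/2\pi$ on $[-3,3]$.

\begin{lem}\label{l:local}
Let $H=H_s$ and $F(E)=\int_0^\infty\chi(t)e^{-itE}dt$, where $\chi$ is smooth on $[0,\infty)$, vanishes for $t\ge T^3$, and has all derivatives $O(T^2)$. Then, w.o.p., for all $x$ and all balls $B$ of radius $O(r)$,
\begin{gather}
\jb H^{-1}(x,x)\le C\lambda\log\lambda,\qquad \|1_B\jb H^{-1}1_B\|\le Cr\log\lambda,\label{e:short}\\
F(H)(x,x)=\tfrac\lambda2\chi(0)+O(\lambda^{1/2}r^{-1}),\label{e:diag}\\
\big\|\jb H^{-1/2}\big(\mc S^+(F(H))-\pi\chi(0)\big)\jb H^{-1/2}\big\|_{\HS}\le r^{1/10}N^{1/2}.\label{e:self}
\end{gather}
\end{lem}

\begin{proof}
For $|E|\le2\sqrt\lambda$, the parametrix gives
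\begin{equation}\label{e:weyl}
\varphi(H-E)(x,x)=\lambda/2\pi+O(\lambda^{1/10}),
\end{equation}
and likewise $1_{[E,E+1]}(H)(x,x)\le C\lambda$. For $Y\ge\sqrt\lambda$, comparison with $P_0$ gives $(H^2+Y^2)^{-1}(x,x)\le C\lambda/Y$. This proves the first bound in \eqref{e:short}. A geodesic spends time $O(r)$ in $B$ per unit length. Egorov's theorem, averaged over unit time, therefore gives $\|1_B1_{[E,E+1]}(H)\|^2\le Cr$ for $|E|\le1/r$. The second bound follows.

We treat separately the cases of $\chi$ supported in $[1,T^3]$ and in $[0,2]$. In the first case, \eqref{e:diag} is \eqref{e:pointwise}. Also, $\iint\sC=O(r)$ gives $\|\mc KF(H)\|\le(r\lambda)^{1/2}r_0^{-C}$. Together with \eqref{e:balls} and \eqref{e:short}, this proves \eqref{e:self}.

In the second case, $T^{-2}F$ is a symbol of order $-1$. Split $F$ by a smooth cutoff at $|E|\asymp\sqrt\lambda$. The inner part is reproduced by convolution with $\varphi$, up to $O(\lambda^{-\infty})$, so \eqref{e:weyl} applies to it. In the outer part we replace $H$ by $\mathsf PP_0$. By the Helffer--Sj\"ostrand formula and the bound on $(H^2+Y^2)^{-1}$, this costs $O(T^2\lambda^{1/2}\|\mc V\|_\infty)$. We then use the local Weyl law \cite{Ho}. The main terms add up to $\frac\lambda{2\pi}\int_{-\lambda/2}^{\lambda/2}F$, which gives \eqref{e:diag}.

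On the range of $1_{|H|\le r^{-1/2}}$, Egorov's theorem and \eqref{e:cov} give
$$\int e^{itH}\vartheta_ue^{-itH}\vartheta_u\,du=r^{-1}\mathsf c(t/r)+O(1_{t\le4r}+\lambda^{-1/3}),\qquad0\le t\le2 .$$
Hence $\mc S^+(F(H))=\pi\chi(0)+O(T^2r^{1/2})$ on that range. On all of $\mc H$ it is $O(T^C)$, by \eqref{e:balls} and \eqref{e:short}. Now \eqref{e:self} follows from H\"older's inequality and $\Tr(\jb H^{-2}1_{|H|\ge Y})\le CN/\jb Y$.
\end{proof}

Up to a negligible error, the lemma applies to $G(z)$ for $|z|\le2$ and $\Im z\ge T^{-2}$, with $\chi(0)=i$.

Sums over geodesics lose powers of $\lambda$, so they bound only high powers of an operator. The following observation recovers its norm.

\begin{lem}\label{l:accretive}
If $\Re X\ge-a$ and $\|X^k\|\le a^k$, then $\|X\|\le3^ka$.
\end{lem}

\begin{proof}
Take $a=1$. Then $Z=(X+2)^{-1}$ has norm at most $1$, and $X=2\sum_{j=1}^{k-1}(1-2Z)^j+X^kZ^{k-1}$.
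\end{proof}

For the rest of this section, $H=H_0$ and $\eta=1/T$.

\begin{lem}\label{l:kato}
W.h.p., $\|\mc S^+(|G(i\eta)|)\|+\|\mc K(|G(i\eta)|\otimes1)\mc K^*\|\le T_1^C$.
\end{lem}

\begin{proof}
We have $|G(i\eta)|\le C\sum_y\Im G(iy)+C\jb H^{-1}$, where $y\in[\eta,1]$ is dyadic. By \eqref{e:balls} and \eqref{e:short}, it suffices to prove $\|\psi G(iy)\psi\|\le T_1^C$, where $r^{1/2}\psi$ is a bump function adapted to $B(x_*,3r)$.

Write $-iG(iy)=\int_0^\infty e^{-ty}e^{-itH}dt$. Let $w(H)$ be the part with $T_1\le t\le T^2$, cut off smoothly. The remainder contributes $O(T_1^C)$ by \eqref{e:short}. Since $\Im G\ge0$, the operator $X=\psi w(H)\psi$ has $\Re X\ge-T_1^C$. By \eqref{e:transport}, the kernel of $X^k$ is, apart from the outer factors $\psi$, a wave of size $T^{Ck}$. Its amplitude is supported on arcs that visit $B(x_*,r_2)$ at $k$ times separated by $T_1$. Hence $\E\|X^k\|_{\HS}^2\le\lambda^CT^{Ck}r_0^{ck}$. Take $k$ large and apply Lemma~\ref{l:accretive}.
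\end{proof}

\subsection{Pairs of geodesics that travel together}
Let $\Omega=\mc K\varphi(H)$, and let $\Pi$ be the orthogonal projection onto $\mathbb C\Omega$. Suppose that $\check F\in C_c^\infty(-T^3,T^3)$ has all derivatives $O(T^2)$. Apply Lemma~\ref{l:local} to both half lines in $\|\mc KF(H)\|^2=\Tr(\bar F(H)\mc S^+(F(H)))$. This gives $N|\int F|^2+O(Nr^{1/20})$. Using it for $\varphi$ and for $F-(\int F)\varphi$, we get
\begin{equation}\label{e:Omega}
\|\Omega\|^2=N(1+O(r^{1/20})),\qquad \mc KF(H)=\Big(\int F\Big)\Omega+O(r^{1/40}N^{1/2}).
\end{equation}

Let $\check w$ be supported in $[T_1,T^2]$, with $|\partial^j\check w|\le C_jT_1^{-j}$. Lift $(x,x')$ and $(y,y')$ in $\mc D$ to pairs of nearby points, and put
$$\mc L(x,x';y,y')=\sum_{\gamma\in\pi_1(M)}\widetilde w(x,\gamma y)\,\overline{\widetilde w(x',\gamma y')}.$$
This is the compression to $\mc D$ of the operator $w(\bH_0)\otimes\bar w(\bH_0)$ on the covering space $\mc Y=\widetilde M^2/\pi_1(M)$ of $M^2$.

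We use the following standard property of the geodesic flow.
\begin{itemize}
\item[(M)] Let $f_1,f_2$ be H\"older functions on the unit tangent bundle, of a fixed exponent, with $\int f_1=0$. Their spectral measure has a density on $(-c,c)$ whose $C^k$ norm is at most $C_k$ times the product of their H\"older norms.
\end{itemize}
For one metric this is contained in \cite{Po}, and also follows from \cite{Liv}. The constants are uniform on $\mc G(\mathfrak m,\lambda)$. Indeed, (M) involves only Ruelle's transfer operator at frequencies near zero. A small perturbation of the metric preserves the Markov coding and moves the roof function and the unstable Jacobian continuously in a H\"older norm \cite{Co}, and our metrics lie in a set compact in $C^{10}$.

\begin{lem}\label{l:ladder}
With $\mu=\int|w|^2$, we have $\|\sC^{1/2}\mc L\,\sC^{1/2}-\mu\Pi\|\le r^{1/50}$ w.o.p.
\end{lem}

\begin{proof}
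A pointwise error $O(r_0^{-C})$ in $\mc L$ contributes $O(rr_0^{-C})$ in Hilbert--Schmidt norm. We neglect such errors. Since $\sum_\gamma J^{-1}\le T^C$, they include the error in \eqref{e:leading}.

Let $v$ and $v'$ be the unit vectors at $x$ and $y$ that point into the arc from $x$ to $\gamma y$. As functions of the two endpoints, $\rho$, $\log J$ and $\Phi$ have mixed derivatives $O(\lambda e^{-c\rho})$, by the exponential decay of Jacobi fields. Replacing $(x,y)$ by $(x',y')$ therefore changes each of them by a function of $(v,x')$ plus the same function of $(v',y')$, up to $O(\lambda^{-\infty})$. These functions are obtained by sending the far endpoint to infinity. They are H\"older, with norm at most $\lambda^C$. Let $b$ be the one for $\rho$. The summand becomes
$$\frac\lambda{2\pi}\,J^{-1}\,\Theta(v,x')\,\Theta(v',y')\;\check w(\rho)\,\overline{\check w(\rho+b(v,x')+b(v',y'))},$$
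where $\Theta$ is bounded and has H\"older norm at most $\lambda^C$.

Average the endpoints over balls of radius $\lambda^{-C}$, and separate $b(v,x')$ from $b(v',y')$ by a Fourier integral. The sum over $\gamma$ becomes a superposition of correlation functions of the geodesic flow, integrated against weights in $\rho$. These weights vanish for $\rho<T_1$, and their Fourier transforms are $O(\lambda^{-\infty})$ away from zero. By (M), we may replace $\sum_\gamma J^{-1}$ by $(2\pi\operatorname{Area}M)^{-1}\int dv\,dv'\,d\rho$. Plancherel's theorem then gives
$$\mc L=\frac1N\int_{-1}^1|w(E)|^2\,\Psi_E(x,x')\,\Psi_E(y,y')\,dE,\qquad \Psi_E=\frac\lambda{4\pi^2}\int_{S_xM}\Theta e^{-iEb}\,dv .$$

To identify $\Psi_E$, take $\check w_1\in C_c^\infty(T_1,T_1+1)$ with $\int\check w_1e^{-iEt}dt=1/2\pi$. Take $\check w_2\in C_c^\infty(T_1-1,T_1+2)$ equal to $e^{iEt}$ on a fixed neighborhood of $[T_1,T_1+1]$. In polar coordinates about $x$, \eqref{e:leading} gives
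$$\int_{\widetilde M}\widetilde w_1(x,y)\,\overline{\widetilde w_2(x',y)}\,dy=\Psi_E(x,x')+O(r_0^{-C}).$$
The left side is the kernel of $F(\bH_0)$ on $\widetilde M$, where $F=w_1\bar w_2$. Here $\int F=1$. Also $\check F$ is supported in $(-2,2)$, so this kernel equals $F(H)(x,x')$ up to $O(\lambda^{-\infty})$. The lemma follows from \eqref{e:Omega}.
\end{proof}

\subsection{Expansion}
\begin{prop}\label{p:expander}
There is $c_1>0$, depending on the exponent of $r_0$, such that for $H=H_0$ and $\eta=1/T$, w.h.p.,
$$\Big\|\sum_{j\ge0}K_j^2\Big\|+\tr D^2\le T_1^C,\qquad \big\|[\tr K_iK_j]_{i,j\ge0}\big\|\le r^{4/5},\qquad \|\widehat R\|\le T^{-c_1}.$$
\end{prop}

\begin{proof}
Lemma~\ref{l:local} gives $|G(i\eta)|(x,x)\le C\lambda\log\lambda$. With Lemma~\ref{l:kato}, this proves the first bound. The second follows from \eqref{e:Ac} and $\Tr(|G|A|G|A)\le T\Tr(|G|A^2)$.

For the third, let $\frac12<\alpha<\frac23$ and
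$$F(E)=(\eta+iE)^{-\alpha}=c_\alpha\int_0^\infty t^{\alpha-1}e^{-\eta t}e^{-itE}dt .$$
Let $w$ be the part with $T_1\le t\le T^2$, cut off smoothly. Write $F^+=F$ and $F^-=\bar F$, and similarly for $w$. Evaluating all functions at $H$, define
\begin{gather*}
Z_\pm=\mc K(F\otimes F^\pm)\mc K^*,\qquad Z=\mc K(|F|\otimes|F|)\mc K^*,\\
\mc N_+=\mc K(w\otimes w)\mc K^*,\qquad \mc N_-=\mc K(w\otimes\bar w)\mc K^*-\sC^{1/2}\mc L\,\sC^{1/2}.
\end{gather*}

\emph{Step 1: $\|\mc N_\pm^k\|\le1$ w.h.p., for some $k$ independent of $\alpha$.}
We compute the kernel of $\mc N_\pm^k$ by \eqref{e:transport}. For the factors $\mc L$ we use Duhamel's formula on $\mc Y$. This is legitimate because the mean square of the error on $\mc Y$ consists of some of the terms of its mean square on $M^2$. Apart from the outer factors $\sC^{1/2}$, we obtain a $2$-wave.

Its amplitude at a pair of arcs $(\gamma_1,\gamma_2)$ is an integral over $k-1$ intermediate \emph{encounters} $(t_i,s_i)$, with integrand $O(r^{1-k})$. These satisfy
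$$\dist(\gamma_1(t_i),\gamma_2(s_i))\le3r,\qquad t_{i+1}-t_i\ge T_1,\qquad s_{i+1}-s_i\ge T_1 .$$
For $\mc N_-$, subtracting $\mc L$ removes exactly those sequences in which the two subarcs between some consecutive encounters close up to a contractible loop. Call an encounter \emph{tangential} if its two lines are within $r_1$ of each other. The set of encounters has measure at most $T^Cr$, and the set of nontangential ones has measure at most $T^Cr^2/r_1$. Thus the amplitude is $O(T^{Ck})$, and the sequences with at least $k/10$ nontangential encounters contribute $O(T^{Ck}r^{k/20})$.

Any other sequence has at least $k/2$ gaps with two tangential ends. Consider a term $\mc F\sim\mc B$ of the mean square that contains such a pair $(\gamma_1,\gamma_2)$. For $\mc N_+$, both arcs lie in $\mc F$, so each tangential encounter is a bad time. For $\mc N_-$, we have $\gamma_1\in\mc F$ and $\gamma_2\in\mc B$. If one of these gaps $[s_i,s_{i+1}]$ meets no special block, then by (F) the arc $\gamma_2$ follows $\gamma_1$ from $t_i$ to a time $t^*$. The lines of $\gamma_1$ at $t^*$ and at $t_{i+1}$ are within $Cr_1$ of each other. Since the loop is not contractible, $|t^*-t_{i+1}|\ge1$, and $t_{i+1}$ is bad. In all cases $\nu(\mc F)+\nu(\mc B)\ge ck-C$, because $T_1\gg\ell$. Lemma~\ref{l:count} gives $\E\|\mc N_\pm^k\|^2_{\HS}\le\lambda^CT^{Ck}r_0^{ck}$, and we take $k$ large.

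\emph{Step 2: positivity.}
Let $Q=1-\Pi$. Up to a negligible error, $|F-w|\le T_1^C\jb E^{-\alpha}$. Moreover,
$$\jb E^{-\alpha}|F(E')|\le C|E-i\eta|^{-1}+C|E'-i\eta|^{-1}.$$
Lemma~\ref{l:kato} therefore gives $Z_\pm=\mc K(w\otimes w^\pm)\mc K^*+O(T_1^C)$. By \eqref{e:self} and \eqref{e:Omega},
$$\mc K(w\otimes w^\pm)\mc K^*\Omega=\mc K\big(w\,\mc S^+(\varphi(H))\,w^\pm\big)=\Big(\int ww^\pm\Big)\Omega+O(r^{1/50}N^{1/2}),$$
and likewise for the adjoints. Here $\int w^2=0$ and $\int w\bar w=\mu$. With Lemma~\ref{l:ladder}, we get
$$QZ_\pm Q=\mc N_\pm+O(T_1^C).$$

Since $|\arg F|\le\alpha\pi/2$, we have $\Re Z_\pm\ge-\pi(\alpha-\frac12)Z$. We also have
$$\Re Z_++\Re Z_-=2\mc K(\Re F\otimes\Re F)\mc K^*\ge\tfrac12Z .$$
Step 1 and Lemma~\ref{l:accretive} now give
$$\|QZQ\|\le4\pi\,3^k(\alpha-\tfrac12)\|QZQ\|+CT_1^C .$$
Choose $c_1=\alpha-\frac12$ so small that the first term can be absorbed.

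As $D^2\le\eta^\alpha|F|$, it follows that $\eta^{-1}\|Q\mc K(D\otimes D)\|^2\le CT^{-2c_1}T_1^C$. On the other hand, \eqref{e:self} gives
$$(D\otimes D)\mc K^*\Omega=D\,\mc S^+(\varphi(H))\,D=D^2+O_{\HS}(r^{1/10}N^{1/2}).$$
Insert these two facts in $\mc S=\mc K^*(\Pi+Q)\mc K+O(r)$ to obtain the bound for $\widehat R$.
\end{proof}

\section{The start of the induction}

Let $\mc C_a=\{z:|\Re z|\le a\Im z\}$ and $\mathbf a(z)=(N^{-1}\Tr G(z)A_j)_{j\ge0}$.

\begin{defn}
A real symmetric $H$ with $\|H\|\le\lambda$ is \emph{$\eta$-good} if, in the notation \eqref{e:hats},
\begin{itemize}
\item[(G1)] $\|\sum_{j\ge1}K_j^2\|\le L$, \ $\sup_xD^2(x,x)\le L\lambda\eta$, \ and $\|K_0\|\le1$;
\item[(G2)] $\|[\tr K_iK_j]_{i,j\ge0}\|\le\kappa$;
\item[(G3)] $\|\widehat R\|\le\epsilon^{1/4}$;
\item[(G4)] for $z\in\mc C_1$ with $\Im z\ge\eta/L^2$, we have $\|[DA_jG(z)A_iD]_{i,j\ge1}\|\le\epsilon$, and if also $|z|\le1$,
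$$\|D(\mc S(G(z))-i\pi)D\|\le\epsilon,\qquad \sup_x|\lambda^{-1}G(z)(x,x)-i/2|\le\epsilon .$$
\end{itemize}
In the block matrix in (G4), $i$ is the row index.
\end{defn}

\subsection{Matrix tools}
We use four tools.

\emph{Concentration.} Consider matrices $X_\mu$ of size at most $\lambda^C$ whose row norm $\|\sum X_\mu X_\mu^*\|^{1/2}$ and column norm $\|\sum X_\mu^*X_\mu\|^{1/2}$ are at most $\sigma$. Then $\|\sum\xi_\mu X_\mu\|=O(\sigma\log\lambda)$, both w.o.p.\ and in every $L^p$. The same holds for stochastic integrals, with the sums integrated in time \cite{Tr1,Tr2}.

\emph{Change of weight.} We have
\begin{equation}\label{e:abs}
|G(i\eta)|=\frac2\pi\int_\eta^\infty\Im G(iy)\frac{dy}{\sqrt{y^2-\eta^2}},
\end{equation}
and the range $y\ge\lambda^{10}$ is always negligible. Let $G'$ and $G$ be the resolvents of $H'$ and $H'+U$. If $\||G'(i\eta)|^{1/2}U|G'(i\eta)|^{1/2}\|\le\frac12$, a Neumann series in \eqref{e:abs} gives
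\begin{equation}\label{e:dom}
|G(i\eta')|\le C\log\lambda\,|G'(i\eta')|,\qquad\eta\le\eta'\le1 .
\end{equation}
By Proposition~\ref{p:expander} and concentration, this applies w.h.p.\ to $H_0$ and $H_s$, in either order, with $\eta=1/T$. In particular, for $H=H_s$ and every $\eta\le 1/T$,
\begin{equation}\label{e:split}
|G(i\eta)|\le C\sum_{\substack{\eta\le y\le1/20\\ y\text{ dyadic}}}\Im G(iy)+C\log\lambda\,\jb{H_0}^{-1}.
\end{equation}
By \eqref{e:balls} and \eqref{e:short}, it follows that for $H_s$ the first two bounds in (G1) are consequences of (G4).

\emph{Taylor's formula.} Let $F$ be holomorphic and $0<\Im z\le y_0$. Expanding from $z+iy_0$, and using Cauchy's estimates on the Taylor polynomial, gives
\begin{equation}\label{e:taylor}
\|F(z)\|\le C_n\sup_{|z'-z-iy_0|\le y_0/2}\|F(z')\|+C_n\log\lambda\sup_{0\le t\le y_0}(\Im z+t)^n\|F^{(n)}(z+it)\| .
\end{equation}
We use this only for $\Im z\ge\lambda^{-2}$.

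\emph{The GOE.} Let $W=(2N)^{-1/2}\sum_{a,b}\xi_{ab}(e_{ab}+e_{ba})$, where the $e_{ab}$ are matrix units. Put $K_{ab}=(2d)^{-1/2}D(e_{ab}+e_{ba})D$. Then
\begin{equation}\label{e:goe}
\sum_{a,b}K_{ab}XK_{ab}=\tr(DXD)D^2+d^{-1}D^2X^{\mathsf t}D^2 .
\end{equation}
Consequently,
\begin{equation}\label{e:chord}
\sum_{j\ge1}K_j\otimes K_j-\sum_{a,b}K_{ab}\otimes K_{ab}=\widehat R+O(d^{-1}).
\end{equation}
For an operator $Y$ with values in $\mc H\otimes\mc E$, let $\|Y\|_{\tr}^2=\|(\tr\otimes\operatorname{id})(YY^*)\|$. If $B$ acts on $\mc H$, then $\|BY\|_{\tr}\le\|B\|\|Y\|_{\tr}$. Treating $e_{ab}$ and $e_{ba}$ separately, we find that
\begin{equation}\label{e:row}
\text{the family }X^*(K_{ab}\otimes1)Y\text{ has row norm at most }2\|X\|\|Y\|_{\tr}.
\end{equation}
The symmetric statement holds for the column norm. If $Y$ is the column $(K_j)_j$, then $\|Y\|^2=\|\sum K_j^2\|$ and $\|Y\|_{\tr}^2=\|[\tr K_iK_j]\|$. Both $\sum K_jBK_j$ and $[K_jBK_i]_{i,j}$ have the form $X^*(B\otimes1)Y$, where $X$ and $Y$ are this column tensored with an identity.

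\subsection{Verification at the first scale}
In this subsection $D_*=D_{1/T}(H_0)$. Hats, $K_j$ and $\tr$ refer to $H_0$ and the scale $1/T$, and $G$ is the resolvent of $H_s$.

\begin{lem}\label{l:pisier}
There is an integer $n$ with the following property. Write $H_s=H'+\sqrt\Gamma\,V$, where $H'$ is a copy of $H_{s-\Gamma}$ independent of $V$. Let $X,Y$ depend only on $H_0$ and $H'$, with norms at most $\epsilon^{-5}$ and with $\|X\|_{\tr},\|Y\|_{\tr}\le r^{1/20}$. Then w.h.p., for $z\in\mc C_3$ and $y=\Im z\in[\epsilon^{100}/T,\epsilon\Gamma]$,
$$y^n\|X^*\,\partial_z^n\widehat G(z)\,Y\|\le r^{1/40}.$$
\end{lem}

\begin{proof}
Call the matrix to be estimated $F(\xi)$, where $V=\sum\xi_jA_j$. Choose $p$ so that $\lambda^{C/p}\le r^{-1/100}$, and let $|||F|||=(\E\Tr(F^*F)^p)^{1/2p}$, conditionally on $H_0$ and $H'$. The Maurey--Pisier inequality \cite{Pi} states that $|||F-\E F|||\le\frac\pi2|||\nabla F\cdot\xi^1|||$, where $\xi^1$ is an independent copy of $\xi$. Iterating it gives
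\begin{equation}\label{e:pisier}
|||F|||\le C_k\sum_{j<k}|||\E_\xi\nabla^jF(\xi^1,\dots,\xi^j)|||+C_k|||\nabla^kF(\xi^1,\dots,\xi^k)||| .
\end{equation}

The last matrix is a finite sum of products $X^*B_0V^1B_1\cdots V^kB_kY$, up to the order of the $V^i=\sum_j\xi_j^iK_j$. The $B_i$ are independent of the $V^i$. By \eqref{e:dom}, $\prod\|B_i\|\le\epsilon^{-Ck}$ w.o.p., with $C$ independent of $n$.

Let $W^i=\sum\xi^i_{ab}K_{ab}$. By Wick's formula, \eqref{e:chord} and Proposition~\ref{p:expander},
$$\|\E(V^i)^{\otimes2p}-\E(W^i)^{\otimes2p}\|\le T^{-c_1/2}.$$
The $2p$-th moment of our product is a linear functional, of norm at most $\lambda^{Cp}$, of its $2p$-fold tensor power with half the factors conjugated. Applying $\prod_i(\E_{V^i}-\E_{W^i})$ to it therefore gives at most $\lambda^{Cp}\epsilon^{-Ckp}T^{-c_1k/2}$. This is at most $\lambda^{-p}$ if we choose $k$ large, and then the exponent of $\epsilon$ small. Expanding $\prod_i(\E_{V^i}-\E_{W^i})$ expresses the moment through moments in which at least one $V^i$ is replaced by $W^i$. In these, we condition on the other factors and use \eqref{e:row}. The last term of \eqref{e:pisier} is thus at most $\lambda^{C/p}\epsilon^{-Ck}r^{1/20}$.

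The other terms involve only the Hermite coefficients in $\xi$, of degree less than $k$, of
$$y^n\partial_z^nG=i\int_0^\infty(iyt)^ne^{itz}e^{-itH_s}dt .$$
Times $t\le\epsilon^{1/2}/y$ contribute $O(\epsilon^{n/2}/y)$, which is negligible for large $n$. So do times $t\ge T^3/2$. The rest is a wave on arcs $\gamma$ of length $t\ge c\epsilon^{-1/2}/\Gamma$. Since $\sC\ge0$, the variance of $\sqrt\Gamma\int_\gamma V$ is at least $\Gamma(ct-Crt^2)\ge c\epsilon^{-1/2}$. Averaging in $V$ against a Hermite polynomial therefore leaves a wave with amplitude $O(\lambda^{-\infty})$. This wave is $O(\lambda^{-\infty})$ w.o.p., by Lemmas~\ref{l:count} and~\ref{l:phase}. Markov's inequality completes the proof.
\end{proof}

Put $\eta_0=\epsilon^{70}/T$.

\begin{prop}\label{p:base}
Let $\Gamma_0/2\le s\le\Gamma_0$ and $\epsilon\eta_0\le\eta\le\eta_0$. Then $H_s$ is $\eta$-good w.h.p. More precisely, {\rm(G2)} holds with bound $r^{3/4}$ and {\rm(G3)} with bound $\epsilon$. Condition {\rm(G4)} holds with bound $\epsilon^2$ for $z\in\mc C_3$ and $\Im z\ge\epsilon^2\eta_0$, with $|z|\le2$ in place of $|z|\le1$. For such $z$ with $|z|\le2$, we also have $|\mathbf a(z)|\le r^{-1}\lambda^{-1/2}$.
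\end{prop}

\begin{proof}
Let $D=D_\eta(H_s)$ and $Z=DD_*^{-1}$. Then $\|Z\|\le\log\lambda$ by \eqref{e:dom}. Hence (G2) and (G3) follow from Proposition~\ref{p:expander}, with a loss $\epsilon^{-C}$. The estimates for $G(x,x)$ and $\mathbf a$ follow from \eqref{e:diag} and \eqref{e:Ac}. The last bound in (G1) holds because $\|A_0\|\le r^{1/2}$. It remains to prove $\|ZB(z)Z^*\|\le\epsilon^2$ for
$$B(z)=\sum_{j\ge1}K_j\widehat GK_j-i\pi D_*^2\qquad\text{and}\qquad B(z)=[K_j\widehat GK_i]_{i,j\ge1}.$$
Apply Lemma~\ref{l:pisier} with $\Gamma=s$, and \eqref{e:taylor} with height $y_1=\epsilon^3/T$. This reduces the claim to $\|ZB(z)Z^*\|\le\epsilon^3$ for $z\in\mc C_7$ and $\Im z\ge y_1/2$.

For such $z$, take $\Gamma=\epsilon^{40}/T$, and let $B'$ be the same matrix formed with $H'$. The resolvent identity, \eqref{e:dom} and concentration give
$$\|B'\|\le\epsilon^{-4},\qquad\|B-B'\|\le\epsilon^{13}.$$
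Moreover $\|B'\|_{\tr}\le r^{1/20}$. For the first matrix this follows from \eqref{e:self}, and for the second from the first two bounds of Proposition~\ref{p:expander}. Now
$$\|ZB'\|^2=\eta T\,\big\|B'^*\,\widehat{|G(i\eta)|}\,B'\big\| .$$
Use \eqref{e:abs}, and below the height $y_2=\epsilon^{42}/T$ apply \eqref{e:taylor} to $B'^*\widehat GB'$. Lemma~\ref{l:pisier} bounds the derivative term by $r^{1/40}$. At heights above $y_2/2$, we have $\|\widehat G\|\le C\epsilon^{-42}\log\lambda$. Therefore $\|ZB'\|^2\le\epsilon^{70-42-8}(\log\lambda)^C$, which suffices.
\end{proof}

\section{Passing to a smaller scale}

In this section $H'$ is a fixed $\eta$-good matrix with $\eta_{\min}\le\eta\le\eta_0$. The notation \eqref{e:hats} refers to $H'$ and $\eta$. Note that $d^{-1}\le Cr^{10}$ and $\tr D^2\le CL$. Put
$$\Gamma=\eta/L^2,\qquad y=\eta/L^3 .$$
Let $(K_\mu)$ be the union of the families $(K_j)_{j\ge1}$ and $(K_{ab})$, and put $\mc T(X)=[K_\nu XK_\mu]_{\mu,\nu}$.

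We write $G$ for the resolvent of $H'+U$, where $U=\sqrt{\gamma_1}\,V+\sqrt{\gamma_2}\,W$ and $\gamma=\gamma_1+\gamma_2\le\Gamma$. Put $h(z)=N^{-1}\Tr G(z)$. We have $\eta^{-1}DUD=\sum c_\mu\xi_\mu K_\mu$, with $|c_\mu|\le L^{-1}$ and $\|\sum K_\mu^2\|\le CL$. So \eqref{e:dom} holds w.o.p. At all points $z$ used below, it gives
\begin{equation}\label{e:apriori}
y^{a-1}\|\widehat{G(z)^a}\|\le C_aL^4,\qquad a\ge1 .
\end{equation}

\subsection{A rough estimate}
\begin{lem}\label{l:rough}
Suppose that $\Im z\ge y/10$, and that $\zeta=z+i\pi\gamma$ lies in $\mc C_1$, with $\Im\zeta\ge\Gamma$ and $|\zeta|\le1$. Then, w.o.p., each of
$$\mc T(\widehat G),\qquad \sum_{j\ge1}K_j\widehat GK_j-i\pi D^2,\qquad \sum_{a,b}K_{ab}\widehat GK_{ab}-i\pi D^2,\qquad h(z)-i\pi$$
has norm at most $L^C\epsilon$.
\end{lem}

\begin{proof}
Let $B=\widehat{(H'-\zeta)^{-1}}$. The first three bounds hold with $B$ in place of $\widehat G$. This follows from (G4), \eqref{e:goe} and, for the blocks of $\mc T$ that contain a $K_{ab}$, from \eqref{e:row} and (G2). By \eqref{e:abs}, we also have $\|\mc T(1)\|\le L^C\epsilon$.

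On $L^2(\mathbb P)$, write $\xi_\mu=\partial_\mu+\partial_\mu^*$ and put $\Lambda=\sum c_\mu K_\mu\partial_\mu^*$. We first estimate operators on polynomials of degree $O(L^{C_1})$, where $C_1$ is a large absolute constant. The commutation relations give
\begin{equation}\label{e:ccr}
\Lambda^*X\Lambda=\sum c_\mu^2K_\mu XK_\mu+\sum c_\mu c_\nu\,\partial_\mu^*K_\nu XK_\mu\partial_\nu ,
\end{equation}
and the last sum is $O(L^C\|\mc T(X)\|)$. Hence $\|\Lambda\|^2\le C/L$ and $\Lambda^*B\Lambda=i\pi(\gamma/\eta)D^2+O(L^C\epsilon)$. It follows that
\begin{equation}\label{e:factor}
\widehat G^{-1}=B^{-1}+\Lambda+\Lambda^*+i\pi(\gamma/\eta)D^2=(1+\Lambda^*B)B^{-1}(1+B\Lambda)+O(L^C\epsilon).
\end{equation}

The identity $B^*D^2B=(\eta/\Im\zeta)\Im B$ and \eqref{e:ccr} give
$$\|DB\Lambda v\|^2=\frac{\pi\gamma}{\Im\zeta}\|Dv\|^2+O(L^C\epsilon)\|v\|^2,\qquad \frac{\pi\gamma}{\Im\zeta}\le1-\frac cL .$$
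Since $B=O(1)$ where $|H'|\ge\eta$, and $D\ge\frac12$ elsewhere, we also have $\|B\Lambda v\|\le2\|DB\Lambda v\|+\frac14\|v\|$. So $B\Lambda$ contracts the norm $\|Dv\|+L^{-2}\|v\|$ by a factor $1-c/L$. The same is true of $B^*\Lambda$. The sums
$$S=\sum_{k<L^2}(-B\Lambda)^k,\qquad S'=\sum_{k<L^2}(-B^*\Lambda)^k$$
therefore have norm at most $L^C$, and they invert $1+B\Lambda$ and $1+B^*\Lambda$ up to $O(e^{-cL})$. With $G_\circ=SBS'^*$, \eqref{e:factor} gives
\begin{equation}\label{e:free}
\widehat G=G_\circ+\widehat G\cdot O(L^C\epsilon).
\end{equation}

The difference $G_\circ-B$ has the form $B\Lambda\cdot O(L^C)+O(L^C)\cdot\Lambda^*B$. The row $(K_\nu B\Lambda)_\nu$ and the column $(\Lambda^*BK_\mu)_\mu$ factor through $\mc T(B)$, so they are $O(L^C\epsilon)$. Thus the first three bounds hold for $G_\circ$.

Let $\Xi$ be one of the first three random matrices. Let $v$ be a fixed alternating product of $\Xi$ and $\Xi^*$, applied to a constant unit vector. Then $v$ is bounded by $\lambda^{O(1)}$. By \eqref{e:apriori}, its $k$-th derivative in $\xi$ has $L^2$ norm at most $C_k\lambda^{O(1)}L^{5k}$. If $C_1>10$, then $v$ is within $O(\lambda^{-\infty})$ of a polynomial of degree $L^{C_1}$. Use \eqref{e:free} in $\langle\Xi v,\Xi v\rangle$. In the error term, move $\widehat G$ to the second factor, which is bounded, and apply \eqref{e:apriori}. This gives
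$$\|\Xi v\|_{L^2}\le L^C\epsilon\|v\|_{L^2}+O(\lambda^{-\infty}),$$
and the same for $\Xi^*$. Hence $\E\Tr(\Xi^*\Xi)^p\le\lambda^C(L^C\epsilon)^{2p}$ for every fixed $p$, which proves the first three bounds. The fourth follows from the third and \eqref{e:goe}, since (G4) forces $\|D\|\ge c$.
\end{proof}

\subsection{Comparison with the GOE}
An \emph{edge} is a matrix $y^{a-1}\widehat{G(z)^a}$, where $a\ge1$ is bounded, $|\Im z|\ge y$, $|z|\le1/5$, and $z$ or $\bar z$ lies in $\mc C_1$. Let $\E_t$ denote expectation for $U=\sqrt{(1-t)\Gamma}\,V+\sqrt{t\Gamma}\,W$.

\begin{lem}\label{l:compare}
Given $q$ and $A$, there is an integer $m$, depending also on the exponent of $\epsilon$, with the following property. If the exponent of $L$ is small enough and $\Phi$ is a product of at most $q$ matrix entries of edges, then
$$\Big|\sum_{j=0}^m(-1)^j\binom mj\E_{j/m}\Phi\Big|=O(\lambda^{-A}).$$
Neither $m$ nor the exponent of $L$ depends on the bound for $a$.
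\end{lem}

\begin{proof}
It suffices to bound $\partial_t^m\E_t\Phi$. By Gaussian integration by parts, this is the expectation of a finite sum of diagrams. A diagram has at most $q$ \emph{strands}, each a matrix entry of a product $B_0K_{\mu_1}B_1K_{\mu_2}\cdots$ in which the $B_i$ are edges. The $2m$ letters $K_\mu$ are joined in pairs by $m$ \emph{chords}. Each chord stands for the tensor on the left of \eqref{e:chord}, times a constant of modulus at most one. We may assume \eqref{e:apriori} and the conclusion of Lemma~\ref{l:rough}.

Let $k$ be large. If $m$ is large in terms of $k$ and $q$, Ramsey's theorem provides $k$ chords in one of the following positions:
\begin{itemize}
\item[(a)] they join two disjoint stretches of strands, in the same order or in opposite orders;
\item[(b)] they span pairwise disjoint intervals of one strand.
\end{itemize}
Pairwise nested and pairwise crossing chords on one strand fall under (a).

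In case (a), write every other chord as a difference of two Gaussian expectations. These Gaussian matrices have norm $O(L^C)$ in all moments. Transposing one stretch if necessary, the tensor product of the two stretches is a product of $k$ copies of \eqref{e:chord}, separated by operators $B\otimes B'$. By (G3), the diagram is at most $\lambda^CL^{C(m+q)}\epsilon^{k/4}$.

In case (b), join the strands by matrix units and read the result as one product of operators. The first end of a chord acts as the column $(K_\mu)_\mu$ and creates a tensor factor that records $\mu$. The second end acts as the row $(\pm K_\mu)_\mu$ and removes this factor. Both have norm $O(L)$. Each of the $k$ disjoint intervals begins with a first end and finishes with a second end. It therefore contains a first end that is followed, after a single edge $B$, by a second end. If these belong to different chords, the three factors form $\mc T(B)$, up to signs. If they belong to the same chord, they form $\sum K_jBK_j-\sum K_{ab}BK_{ab}$. Both are $O(L^C\epsilon)$, by Lemma~\ref{l:rough} and Cauchy's estimates. The diagram is at most $L^{C(m+q)}\epsilon^k$.

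Choose $k$ so that $\lambda^{C+1}\epsilon^{k/4}\le\lambda^{-A}$. Then choose $m$, and then $L$ so that $L^{C(m+q)}\le\lambda$.
\end{proof}

\subsection{High derivatives of the resolvent}
For $\Im z>0$ define
\begin{gather*}
F_1=\sum_{j\ge1}K_j\widehat G(z)K_j,\qquad F_2=[K_j\widehat G(z)K_i]_{i,j\ge1},\qquad F_3=K_0\widehat G(z)K_0,\\
F_4=\lambda^{-1}G(z)(x,x),\qquad F_5=\eta^{-1/2}\mathbf a(z)=(\tr\widehat G(z)K_j)_{j\ge0},\qquad F_6=\widehat R\,\big(\widehat G(z)\otimes\widehat G(z')\big)\widehat R,\\
F_7=\big[\tr\widehat G(z)K_i\widehat G(z')K_j\big]_{i,j\ge0}-1_{\Im z'<0}\,\frac{(\mathbf a(z)-\mathbf a(z'))^{\otimes2}}{2\pi i\,(z-z')} .
\end{gather*}
Put $\delta_1=\dots=\delta_4=\kappa^{1/2}$, $\delta_5=d^{-1}$, $\delta_6=\epsilon$ and $\delta_7=\epsilon\kappa$.

\begin{prop}\label{p:step}
There is an integer $n$ such that the following holds w.h.p.\ for $U=\sqrt\Gamma\,V$. If $z\in\mc C_1$, $y\le\Im z\le2y$, $z'\in i\R$ and $y\le|z'|\le1/10$, then every derivative of order $n$ in $(z,z')$ satisfies
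$$y^n\|\partial^nF_l\|\le\epsilon^{-1/4}\delta_l,\qquad 1\le l\le7.$$
The same is true if $G(z')$ is replaced by a fixed matrix $X$ with $\|\widehat X\|\le L$, and the second term of $F_7$ is omitted.
\end{prop}

\begin{proof}
We claim that for $U=\sqrt{\Gamma-\gamma}\,V+\sqrt\gamma\,W$ with $\Gamma/m\le\gamma\le\Gamma$, and $n$ large in terms of the exponent of $L$,
\begin{equation}\label{e:claim}
y^n\|\partial^nF_l\|\le L^C\delta_l\qquad\text{w.o.p.}
\end{equation}
This suffices. Indeed, choose $p$ with $\lambda^{C/p}\le\epsilon^{-1/10}$. The quantity $\Tr|y^n\partial^nF_l|^{2p}$ is a combination of products of at most $4p$ entries of edges, with coefficients of total size $O(\lambda^{Cp})$. Lemma~\ref{l:compare} and \eqref{e:claim} bound its expectation under $\E_0$ by $\lambda^C(L^C\delta_l)^{2p}$, and Markov's inequality applies. The order of choices is $p$, then $m$, then $L$, then $n$.

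\emph{Characteristics.}
Realize $\sqrt\gamma\,W$ as a matrix Brownian motion $W_t$ at time $\gamma$. A subscript $t$ refers to $H'+\sqrt{\Gamma-\gamma}\,V+W_t$. By Lemma~\ref{l:rough} and the contraction principle, the equation $\omega=z+\gamma h_0(\omega)$ has a holomorphic solution on the convex set
$$\mc O=\{z:|\Re z|<\Im z+\gamma,\ |z|<1/4\},$$
with $h_0(\omega(z))=i\pi+O(L^C\epsilon)$ and $\omega'=1+O(L^C\epsilon)$. For $z'$ in the lower half plane we use the complex conjugate solution. For $\Im z\ge y/2$, put
$$z_t=z+(\gamma-t)h_0(\omega(z)),\qquad G=G_t(z_t),\qquad \Delta_t=h_t(z_t)-h_0(z_0).$$
Lemma~\ref{l:rough} applies along this curve. It\^o's formula gives
\begin{equation}\label{e:ito}
d\widehat G=-\sum_{a,b}\widehat GK_{ab}\widehat G\,\frac{dB_{ab}}{\sqrt\eta}+\big(\Delta_t\,\widehat GD^2\widehat G+d^{-1}\widehat GD^2\widehat GD^2\widehat G\big)\frac{dt}\eta,
\end{equation}
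with independent standard Brownian motions $B_{ab}$. For traces we use
\begin{equation}\label{e:trace}
\sum_{a,b}|\tr(XK_{ab})|^2\le2d^{-2}\tr|DXD|^2 .
\end{equation}
Apply \eqref{e:ito} to $h=\tr(D^2\widehat G)$. The martingale is $O(L^C/d)$ by \eqref{e:trace}. The coefficient of $\Delta_t\,dt$ is $h_t'(z_t)=O(L^C\epsilon/y)$. Gronwall's lemma gives $\Delta_t=O(L^C/d)$. The drift in \eqref{e:ito} therefore contributes $O(L^C/d)$ to each of $F_1,\dots,F_6$ and to the first term of $F_7$.

\emph{Martingales.}
For $F_1,\dots,F_4$ the martingale is $O(L^C\kappa^{1/2})$, by \eqref{e:row}, (G1) and (G2). In the case of $F_4$ we take $X=Y=(\lambda\eta)^{-1/2}D(\cdot,x)$. The same bound holds for $F_6$, because
$$(\tr\otimes\operatorname{id})\Big(\sum K_j\otimes K_j\Big)^2=\sum\tr(K_iK_j)K_iK_j\le\kappa L$$
implies $\|\widehat R\|_{\tr}\le L^C\kappa^{1/2}$. For $F_5$ and the first term of $F_7$, sum \eqref{e:trace} over the free indices and use (G1). These martingales are $O(L^C/d)$.

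We have shown that $F_l(z)$, for $l\le5$, is within $L^C\delta_l$ of the same expression formed with $G_0(\omega(z))$. The latter is holomorphic and $O(\lambda^C)$ on a disc of radius $c\gamma\ge cLy/m$. Its $n$-th derivative is thus $O(\lambda^C(Ly)^{-n})$, which is negligible for large $n$. Cauchy's formula on a circle of radius $y/2$ bounds the derivative of the error. This proves \eqref{e:claim} for $l\le5$, and for the variants with a fixed matrix $X$.

\emph{Brackets.}
For $F_6$ and $F_7$ we argue in the same way in two variables. We choose circles of radii in $[y/10,y/2]$ on which $|z-z'|\ge cy$. Then $|z_t-z_t'|\ge cy$ as well. It remains to treat the quadratic covariation of $G$ and $G'=G_t(z'_t)$. Put
$$Y=\widehat GD^2\widehat G'=\eta\,\frac{\widehat G-\widehat G'}{z_t-z_t'} .$$
By \eqref{e:goe}, the bracket in $F_6$ has norm at most $d^{-1}(\|\widehat RY\|_{\HS}^2+L^C)\,dt/\eta$. Lemma~\ref{l:rough} shows that the matrix $\widehat RY$ has operator norm $O(L^C\epsilon)$. By (G1), the map $\widehat R$ increases operator norms by at most $L^C$, and $\tr|Y|\le L^C$. Hence
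$$d^{-1}\|\widehat RY\|_{\HS}^2=\tr(Y^*\,\widehat R\widehat RY)\le L^C\epsilon .$$
This proves \eqref{e:claim} for $F_6$.

The bracket in the first term of $F_7$ is $(v^{\otimes2}+O(L^C/d))\,dt/\eta$, where
$$v=(\tr YK_j)_{j\ge0}=\eta^{1/2}\,\frac{\mathbf a_t(z_t)-\mathbf a_t(z_t')}{z_t-z_t'} .$$
By (G2) and the identity $\widehat G'^*D^2\widehat G'=\eta\Im\widehat G'/\Im z_t'$, we have $|v|^2\le L^C\kappa\min(1,\eta/|z'|)$. By the estimate for $F_5$, the numerator of $v$ is constant in $t$ up to $O(L^C\eta^{1/2}/d)$. Call its initial value $\mathbf b$. Since $z_t-z_t'$ is affine in $t$, the bracket integrates to
$$\frac{\gamma\,\mathbf b^{\otimes2}}{(z-z')(\omega(z)-\omega(z'))}+O(L^C/d).$$
If $\Im z'>0$, the main term is a quotient of divided differences. It is holomorphic on a polydisc of radius $c\gamma$, so its derivatives are negligible as before. If $\Im z'<0$, it equals
$$\frac{\mathbf b^{\otimes2}}{h_0(\omega(z))-h_0(\omega(z'))}\Big(\frac1{z-z'}-\frac1{\omega(z)-\omega(z')}\Big).$$
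The second summand is again holomorphic on such a polydisc. In the first, the difference of the values of $h_0$ is $2\pi i+O(L^C\epsilon)$, and $|\mathbf b|^2/|z-z'|\le L^C\kappa$. So the first summand cancels the second term of $F_7$ up to $O(L^C\epsilon\kappa)$. This proves \eqref{e:claim}.
\end{proof}

\section{Proof of Theorem~\ref{t:local}}

\subsection{The induction}
Put $y_0=\eta_0/L^4$. We prove by induction on $j$ that $H_s$ is $\eta$-good w.h.p.\ whenever
$$\max(y_0L^{-j},\eta_{\min})\le\eta\le\eta_0,\qquad \Gamma_0/2+j\eta_0\le s\le\Gamma_0 .$$
Proposition~\ref{p:base} covers all $\eta\ge y_0$. Assume the claim for $j$, and let $s$ and $\eta\le y_0$ be in the range for $j+1$. Put $H=H_s$ and $D=D_\eta(H)$.

For each $y=2^k\eta/L^2\le2y_0$ with $k\ge0$, write $H=H'+\sqrt{Ly}\,V$. By the inductive hypothesis, $H'$ is $L^3y$-good w.h.p., and we apply Proposition~\ref{p:step} conditionally on $H'$. Written without hats, the functionals are
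\begin{gather*}
D'\mc S(G)D',\qquad [D'A_jGA_iD'],\qquad D'A_0GA_0D',\qquad\lambda^{-1}G(x,x),\qquad (L^3y)^{-1/2}\mathbf a,\\
(D'\otimes D')R\,(G(z)\otimes G(z'))\,R(D'\otimes D'),\qquad N^{-1}[\Tr G(z)A_iG(z')A_j]-\cdots,
\end{gather*}
where $D'=D_{L^3y}(H')$ and the dots stand for the second term of $F_7$. By \eqref{e:dom}, $D^2\le C\log\lambda\,D'^2$. So we may replace $D'$ by $D$ at the cost of a power of $\log\lambda$. We now have derivative bounds at every height between $\eta/L^2$ and $2y_0$.

Apply \eqref{e:taylor}, with Proposition~\ref{p:base} controlling the values near height $y_0$. The quantities in (G4) are at most $C\epsilon^2+\epsilon^{-1}\kappa^{1/2}\le\epsilon$. This proves (G4), and with it the first two bounds in (G1). In the same way,
\begin{equation}\label{e:center}
|\mathbf a(z)|\le r^{-2}\lambda^{-1/2}\qquad\text{for }z\in\mc C_1,\ |z|\le1,\ \Im z\ge\eta/L^2 .
\end{equation}
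At heights above $y_0/2$ we have $\|A_0GA_0\|\le2r/y_0$. Thus \eqref{e:abs} and \eqref{e:taylor} give $\|K_0\|^2=\|DA_0|G(i\eta)|A_0D\|\le1$. This completes (G1).

For the remaining conditions, note that
\begin{align*}
[\tr K_iK_j]&=N^{-1}\big[\Tr|G(i\eta)|A_i|G(i\eta)|A_j\big],\\
\|\widehat R\|^2&=\big\|(D\otimes D)R\,(|G(i\eta)|\otimes|G(i\eta)|)\,R(D\otimes D)\big\| .
\end{align*}
Both expressions are monotone in each factor $|G(i\eta)|$. We may therefore use \eqref{e:split} in both factors. This leaves $O(\log^2\lambda)$ terms, in which each factor is $\jb{H_0}^{-1}$ or a resolvent at a point of the imaginary axis. By \eqref{e:dom}, $\jb{H_0}^{-1}$ is an admissible fixed matrix in Proposition~\ref{p:step}.

If no factor has height below $y_0$, both are dominated by $C\log\lambda\,|G(iy_0)|$, and Proposition~\ref{p:base} at scale $y_0$ applies. Otherwise, move both spectral parameters away from the real axis by $t\in[0,y_0]$ and use Taylor's formula in $t$. The Taylor polynomial is again bounded by Proposition~\ref{p:base}. The remainder is bounded by Proposition~\ref{p:step}, at the smaller of the two heights, after exchanging the factors or conjugating if necessary. By \eqref{e:center} and Cauchy's estimates, the second term of $F_7$ contributes $O(r^{-4}\lambda^{-1}/\eta)=O(r^6)$. Altogether,
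$$\|[\tr K_iK_j]\|\le(r^{3/4}+\epsilon^{3/4}\kappa+r^6)(\log\lambda)^C\le\kappa,\qquad \|\widehat R\|^2\le(\epsilon^2+\epsilon^{3/4})(\log\lambda)^C\le\epsilon^{1/2}.$$
This proves (G2) and (G3). Each step multiplies the probability of failure by $O(\log\lambda)$, and the number of steps is independent of $\lambda$. Hence $H_{\Gamma_0}$ is $\eta_{\min}$-good w.h.p.

\subsection{Conclusion}
Let $H=H_{\Gamma_0}$ and $\eta=\eta_{\min}=\lambda^{-1+10\beta}$, and let $u$ be as in Theorem~\ref{t:local}. Then $\|P_0u\|\le r^{-1}$. The spectral theorem and the local Weyl law give
$$\|(1-\mathsf P)u\|_{L^2}\le2r^{-1}\lambda^{-1},\qquad \|(1-\mathsf P)u\|_{L^\infty}\le Cr^{-1}.$$
Thus $v=\mathsf Pu$ satisfies $\|(H-i\eta)v\|\le3\eta$. By (G4),
$$|v(x)|^2\le\frac{\Im G(i\eta)(x,x)}\eta\,\|(H-i\eta)v\|^2\le9\lambda\eta=9\lambda^{10\beta}.$$
Finally, $\|D^{-1}v\|^2\le3$ and $\|K_0\|\le1$ give
$$|\langle fv,v\rangle|=r^{-1/2}\eta^{1/2}\,|\langle K_0D^{-1}v,D^{-1}v\rangle|\le3\lambda^{-\frac12+\frac{11}2\beta}.$$
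These estimates prove Theorem~\ref{t:local}. \qed

\end{document}
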